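\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pt}{\partial_\theta}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{The stability threshold of Oseen's vortex\\ and Arnold's variational principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
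\maketitle

\begin{abstract}
We study Oseen's vortex at large circulation Reynolds number $\alpha$, in the
Gaussian weighted $L^2$ space. We show that perturbations of size at most
$c|\alpha|^{1/2}$ decay with constants independent of $\alpha$, and become
axisymmetric at the optimal rate $|\alpha|^{1/3}$. The best previous threshold
was $|\alpha|^{1/6}/\log|\alpha|$. The exponent $1/2$ is optimal: the conclusion
fails for some data of size $C|\alpha|^{1/2}(\log|\alpha|)^3$. The proof combines
an averaging estimate for the Rayleigh equation with an Arnold functional adapted
to a time-dependent radial flow. We also prove that the Gaussian vortex and the
algebraic vortices with exponent $\kappa\ge2$ are global maximizers of their free
energy, as conjectured by Gallay and \v{S}ver\'ak.
\end{abstract}

\section{Introduction}\label{sec1}

The differential rotation of a planar vortex winds perturbations into thin
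filaments, which viscosity removes quickly. The purpose of this paper is to
determine how large a perturbation of Oseen's vortex can be absorbed in this way.
Our starting point is the work of Gallay and \v{S}ver\'ak \cite{GS}, who showed
that Arnold's variational method \cite{Arn} gives stability in the presence of
viscosity, for perturbations whose size does not depend on the Reynolds number.
We find that the admissible size grows like the square root of the Reynolds
number, and that no larger power is possible. We also settle the question of
global maximality raised in \cite{GS}.

\subsection{Oseen's vortex and its basin of attraction}\label{ssec11}

In self-similar variables the two-dimensional vorticity equation reads
\begin{equation}\label{NS}
  \partial_t\om+u\cdot\nabla\om\,=\,\cL\om\,,\qquad
  \cL\,=\,\Delta+\tfrac12\,x\cdot\nabla+1\,,
\end{equation}
where $u$ is given by the Biot-Savart law. Oseen's vortices are the equilibria
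$\alpha G$, where $\alpha\in\R$ is the circulation Reynolds number. In polar
coordinates $(r,\theta)$, the profile $G$ and its angular velocity $\Om$ are
\[
  G\,=\,\frac{1}{4\pi}\,e^{-r^2/4}\,,\qquad \Om\,=\,\frac{1-e^{-r^2/4}}{2\pi r^2}\,.
\]
If $\om=\alpha G+w$, $\Delta\psi=w$ and $v=\nabla^\perp\psi$, then
\begin{equation}\label{weq}
  \partial_tw+\alpha\Lambda w+v\cdot\nabla w\,=\,\cL w\,,\qquad
  \Lambda w\,=\,\Om\,\pt w+\tfrac12\,G\,\pt\psi\,.
\end{equation}
Let $X=L^2(\R^2,G^{-1}\D x)$, with norm $\|\cdot\|$ and scalar product
$\jp{\cdot,\cdot}$. Let $X_1$ be the subspace defined by
$\int w\dd x=\int x_jw\dd x=0$ for $j=1,2$. We denote by $P$ the average over
$\theta$, and we set $w^\perp=w-Pw$. Equation \eqref{weq} is globally well-posed
in $X_1$, and for $\alpha\ne0$ the moment conditions can always be achieved by
choosing the circulation and the center of the vortex \cite{GW,Ga2}.

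Gallay and Wayne \cite{GW} proved that every solution of \eqref{NS} converges to
an Oseen vortex, but their argument does not control the time this takes.
Exponential decay with uniform constants holds in a ball whose radius is
independent of $\alpha$, see \cite{Ga1}. Such an estimate is derived from
Arnold's quadratic form in \cite[Theorem~4.5]{GS}, with $G^{-1}$ replaced by the
slightly smaller weight $\cA=4r^{-2}(e^{r^2/4}-1)$.

Li, Wei and Zhang \cite{LWZ} showed that the resolvent of $\cL-\alpha\Lambda$,
restricted to $X_1\cap\ker P$, has maximal norm of order $|\alpha|^{-1/3}$ on the
imaginary axis. For the linearized equation this gives decay at the rate
$|\alpha|^{1/3}$, see \cite{Wei}, and excludes any faster uniform rate. Using
that bound, Gallay \cite[Theorem~1.3]{Ga2} proved that, if $w_0\in X_1$ and
$\|w_0\|\le c(1+|\alpha|)^{1/6}/\log(2+|\alpha|)$, then
\begin{equation}\label{Gallay}
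  \|w(t)\|\,\le\,Ce^{-t}\|w_0\|\,,\qquad
  \|w^\perp(t)\|\,\le\,C\|w_0\|\exp\Bigl(-\frac{\mu(1+|\alpha|)^{1/3}\,t}{\log(2+|\alpha|)}\Bigr)\,.
\end{equation}
To our knowledge this is the best result available, and the optimal size of
$w_0$ is left open in \cite[Remarks~1.4]{Ga2}. For the corresponding problem near
the Couette flow, at low regularity, see \cite{MZ,LMZ}.

\subsection{A heuristic computation}\label{ssec12}

Near the origin, $G(0)-G(r)$ is of order $r^2$. A radial perturbation of norm
$|\alpha|\delta^3$ is therefore enough to make the vorticity constant in a disk
of radius $\delta$. That disk rotates as a rigid body, and nothing is mixed
inside it until diffusion restores the shear, which takes a time $\delta^2$. This
is compatible with decay at the rate $|\alpha|^{1/3}$ only if
$\delta\lesssim|\alpha|^{-1/6}$, that is, if the perturbation is not larger than
$|\alpha|^{1/2}$. We shall prove that this obstruction is real, and that none
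appears at a smaller size.

\subsection{Overview of our results}\label{ssec13}

\subsubsection{The threshold}

Our main result is Theorem~\ref{thm:main}. It states that \eqref{Gallay} holds,
without the logarithm in the decay rate, as soon as
\[
  \|w_0\|\,\le\,c\,(1+|\alpha|)^{1/2}\,.
\]
Corollary~\ref{cor:A} gives the same radius in \cite[Theorem~4.5]{GS}. In the
opposite direction, Theorem~\ref{thm:opt} shows that the conclusion of
Theorem~\ref{thm:main} fails for some data of size
$C|\alpha|^{1/2}(\log|\alpha|)^3$, and that even \eqref{Gallay} fails at the size
$C|\alpha|^{1/2}(\log|\alpha|)^{9/2}$. Thus the exponent is exactly $1/2$. We do
not close the logarithmic gap. The counterexample concerns the second estimate in
\eqref{Gallay}, and we do not know whether the first one alone persists for
larger data.

At this size the nonlinearity is not a perturbation of the linearized semigroup.
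We use instead an inviscid estimate for the Rayleigh equation, proved in
Section~\ref{sec2}, in which the viscous and the nonlinear terms both appear as
sources. It shows that the non-radial part of the solution lives at small scales.
In Section~\ref{sec3} we combine this information with an Arnold functional built
on a radial flow, which is updated after each time step of order
$|\alpha|^{-1/3}$.

Several ingredients come from earlier work. The estimate of Section~\ref{sec2} is
a form of the limiting absorption principle, which was developed for vortices in
\cite{BCV}, and its proof follows the pattern of kinetic averaging lemmas
\cite{Bou}. For the first angular mode we use the wave operator of \cite{LWZ}.
Space-time bounds are obtained from resolvent bounds as in \cite{CLWZ}, and the
idea of perturbing around a flow that solves the heat equation is used in
\cite{BVW}.

\subsubsection{The free energy}

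To a radial vortex $\bar\om$ with stream function $\bar\psi$, Arnold's method
associates the free energy
\begin{equation}\label{Fdef}
  F(\om)\,=\,E(\om)+\int_{\R^2}\Phi(\om)\dd x\,,\qquad
  E(\om)\,=\,-\frac1{4\pi}\iint\log|x-x'|\,\om(x)\om(x')\dd x\dd x'\,,
\end{equation}
where $\Phi'(\bar\om)=\bar\psi$. The existence of maximizers at fixed mass is
proved in \cite[Theorem~3.4]{GS}. It is conjectured there, on numerical grounds,
that the Gaussian vortex and the vortices $(1+r^2)^{-\kappa}$ with $\kappa\ge2$
are such maximizers. Only the case $\kappa=2$ was known, through the logarithmic
Hardy-Littlewood-Sobolev inequality \cite{CL}. In Section~\ref{sec5}, which is
independent of the others, we give a simple criterion that proves the conjecture.
The argument adapts the combination of radial mass transport and Jensen's
inequality used for Keller-Segel energies in \cite{CC,CCH}.

\medskip\noindent{\bf Notation.} We write $A\lesssim B$ if $A\le CB$ with an
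absolute constant $C$, and $A\approx B$ if also $B\lesssim A$. Unweighted
Lebesgue norms are denoted by $\|\cdot\|_p$, and $\jp{x}=\jp{r}=(1+r^2)^{1/2}$.
The space $Z$ is defined by the norm
$\|w\|_Z^2=\|\nabla w\|^2+\|\jp{x}w\|^2$, and $Z'$ is its dual with respect to
$\jp{\cdot,\cdot}$, so that $\|\div F\|_{Z'}\lesssim\|F\|$. Since
$G^{-1/2}\cL G^{1/2}=\Delta-r^2/16+1/2$, the operator $\cL$ is selfadjoint in $X$,
and on $X_1$ we have $\cL\le-1$ and $-\jp{\cL w,w}\approx\|w\|_Z^2$. Solutions of
\eqref{weq} belong to $L^2_{\rm loc}([0,\infty),Z)$ and are smooth for $t>0$.

\section{The Rayleigh equation}\label{sec2}

In this section, in Section~\ref{ssec31} and in Appendix~\ref{ssecA1}, the
weight $\rho$ that defines $X$ may be either $G^{-1}$ or $\cA$. We only use that
it is radial, with $\jp{r}^{-2}G^{-1}\lesssim\rho\lesssim G^{-1}$ and
$|\nabla\rho|\lesssim r\rho$.

Fix $\lambda\in\R$ and an integer $k\ne0$. Let $w\in Z$ be of the form
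$w(r)e^{ik\theta}$, let $\psi$ be its stream function, and set
\begin{equation}\label{Ray}
  f\,=\,(\Om-\lambda)\,w+\tfrac12\,G\,\psi\,.
\end{equation}
We wish to bound $\psi$ and $w$, uniformly in $k$ and $\lambda$, using one
derivative of $w$ and a negative norm of $f$.

\begin{thm}\label{thm:Ray}
If $|k|=1$, assume that $\int_0^\infty w(r)\,r^2\dd r=0$. Then
\begin{equation}\label{Ray1}
  \|\nabla\pt\psi\|_2^2\,\lesssim\,|k|\,\|w\|_Z\|f\|_{Z'}\,.
\end{equation}
If moreover $R\ge1$ and $\lambda\le\Om|_{r=R+2}$, then
\begin{equation}\label{Ray2}
  \|\nabla\pt\psi\|_2\,\lesssim\,R^C\Bigl(|k|\,\|f\|_{Z'}
  +e^{-R^2/8}\bigl(|k|\,\|w\|_Z\|f\|_{Z'}\bigr)^{1/2}\Bigr)\,.
\end{equation}
\end{thm}

By conjugation we may suppose that $k\ge1$. In Sections~\ref{ssec21} and
\ref{ssec22} we use the variable $s=\log r$. Primes, integrals and Lebesgue norms
refer to $s\in\R$. We set
\[
  [\zeta]_k^2\,=\,\|\zeta'\|_2^2+k^2\|\zeta\|_2^2\,,\qquad\hbox{so that}\quad
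  \|\zeta\|_\infty\le k^{-1/2}[\zeta]_k\,,
\]
and we denote by $[\,\cdot\,]_k^*$ the dual norm. Note that $2\pi[\zeta]_k^2$ is
the Dirichlet integral of $\zeta e^{ik\theta}$ over the plane. Define
\[
  S\,=\,-\Om'\,=\,2\Om-G\,,\qquad g\,=\,\tfrac12\,r^2G\,=\,S'+2S\,,\qquad
  \gamma\,=\,g/S\,.
\]
Then $S\approx r^2\jp{r}^{-4}$, $|S'|\lesssim S$, $\gamma\approx\jp{r}^4G$ and
$|\gamma'|\lesssim\jp{r}^6G$. With $W=r^2w$ and $\Gamma=r^2f$, relation
\eqref{Ray} becomes
\begin{equation}\label{Rays}
  (\Om-\lambda)W+g\psi\,=\,\Gamma\,,\qquad \psi''-k^2\psi\,=\,W\,.
\end{equation}
Let $s_\lambda\in[-\infty,+\infty]$ be the point where $|\Om-\lambda|$ is minimal,
and let $S_\lambda=S(s_\lambda)$. Integrating $S$ between $s$ and $s_\lambda$, we
find
\begin{equation}\label{geom}
  |\Om(s)-\lambda|\,\gtrsim\,\min(1,|s-s_\lambda|)\bigl(S(s)+S_\lambda\bigr)\,,
  \qquad S\,\lesssim\,S_\lambda+|\Om-\lambda|\,.
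\end{equation}

\subsection{A regularized inverse of $\Om-\lambda$}\label{ssec21}

Consider a real function $m_0\in C^\infty(\R)$ such that
\begin{equation}\label{m0}
  m_0(z)\,=\,1/z\quad\hbox{for }|z|\ge2\,,\qquad \int_\R\bigl(1-zm_0(z)\bigr)\dd z\,=\,0\,.
\end{equation}
Given $\eta>0$, we define
\[
  m\,=\,\frac1\eta\,m_0\Bigl(\frac{\Om-\lambda}{\eta}\Bigr)\,,\qquad
  \vartheta\,=\,1-(\Om-\lambda)m\,.
\]
We are free to choose $m_0$ inside the critical layer, and we use this freedom
to make the Rayleigh operator coercive.

\begin{lem}\label{lem:coer}
One can choose $m_0$ so that, for all $\lambda\in\R$, $\eta>0$, $k\ge2$ and
$\zeta\in H^1(\R)$,
\begin{equation}\label{coer}
  [\zeta]_k^2-\int gm|\zeta|^2\,\gtrsim\,[\zeta]_k^2\,.
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat $k=2$. Fix a smooth function $n_0$ satisfying \eqref{m0},
such that $n_0(z)\le0$ for $z\le1$ and $n_0(z)\le1/z$ for $z>0$. The integral
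condition is met by taking $n_0$ sufficiently negative on part of $[-2,-1]$. We
shall take $m_0=n_0-K_0\phi$, where $\phi\ge0$ is smooth and even, has integral
one, and is supported in $[-\sigma_0,\sigma_0]$. This preserves \eqref{m0}. Let
$n$ be obtained from $n_0$ as $m$ is from $m_0$, and let
$Q(\zeta)=[\zeta]_2^2-\int gn|\zeta|^2$. Since $m\le n$, the left-hand side of
\eqref{coer} is at least $Q(\zeta)$. We need two observations.

\smallskip\noindent{\bf Claim 1:} For any $\chi\in W^{1,\infty}(\R)$,
\begin{equation}\label{form}
  \Bigl|\int\chi Sn\,\zeta_1\zeta_2\Bigr|\,\lesssim\,
  \|\chi\|_{W^{1,\infty}}\|\zeta_1\|_{H^{3/4}}\|\zeta_2\|_{H^{3/4}}\,.
\end{equation}
Indeed $S|n|\lesssim1/\min(1,|s-s_\lambda|)$ by \eqref{geom}, so we only have to
consider $J=[s_\lambda-1,s_\lambda+1]$, with $s_\lambda$ finite. As
$H^{3/4}\subset C^{1/4}$, we can replace $\chi\zeta_1\zeta_2$ on $J$ by its value
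at $s_\lambda$. Finally $\int_JSn=\int_{-z_-}^{z_+}n_0(z)\dd z$ with
$z_+\approx z_-\approx S_\lambda/\eta$, and this integral is bounded.

\smallskip\noindent{\bf Claim 2:} If $\Om>\lambda$ on an open interval $I$ and
$\zeta\in H^1_0(I)$, then
\begin{equation}\label{Hardy}
  \int_I\frac{g}{\Om-\lambda}\,|\zeta|^2\,\le\,\int_I\bigl(|\zeta'|^2+|\zeta|^2\bigr)\,.
\end{equation}
Indeed $Y=e^s(\Om-\lambda)$ is a positive solution of $-Y''+Y=gY/(\Om-\lambda)$
on $I$. For compactly supported $\zeta$, the difference of the two sides is thus
$\int Y^2|(\zeta/Y)'|^2$, and the general case follows from Fatou's lemma.

\smallskip\noindent{\bf Case 1:} $\lambda\ge\Om(-\infty)-\eta$. Then $n\le0$ and
there is nothing to prove.

\smallskip\noindent{\bf Case 2:} $\lambda\le\lambda_0$, where $\lambda_0>0$ is
chosen as follows. We have $g/\Om=4\sigma^2/(e^\sigma-1)\le4$, where
$\sigma=r^2/4$. Combining this bound and \eqref{Hardy} for $\lambda=0$, with
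weights $3/7$ and $4/7$, we get $\int g\Om^{-1}|\zeta|^2\le\frac47[\zeta]_2^2$.
Let $\chi$ be a cutoff equal to $0$ for $s\le s_0$ and to $1$ for $s\ge s_0+1$,
and let $\lambda_0=\Om(s_0+1)/4$. Then $(1-\chi)n\le4/(3\Om)$, and \eqref{form}
gives
\[
  \int gn|\zeta|^2\,\le\,\Bigl(\frac{16}{21}+C\|\chi\gamma\|_{W^{1,\infty}}\Bigr)[\zeta]_2^2\,.
\]
We fix $s_0$ so large that the factor in parentheses is less than one.

\smallskip\noindent{\bf Case 3:} $\lambda_0<\lambda<\Om(-\infty)-\eta$. Now
$s_\lambda$ is finite and bounded from above. Hence $\gamma\gtrsim1$ for
$s\le s_\lambda+1$, and $S_\lambda\gtrsim\Om(-\infty)-\lambda>\eta$. If
$\zeta(s_\lambda)=0$, Claim~2 on $(-\infty,s_\lambda)$ shows that
$Q(\zeta)\ge3\|\zeta\|_2^2$. Claim~1 and interpolation give
$Q(\zeta)\ge\frac12[\zeta]_2^2-C\|\zeta\|_2^2$. So $Q(\zeta)\gtrsim[\zeta]_2^2$
for such $\zeta$. For general $\zeta$ we subtract
$\zeta(s_\lambda)e^{-|s-s_\lambda|}$ and use \eqref{form} again, to obtain
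\[
  Q(\zeta)\,\ge\,c\,[\zeta]_2^2-C|\zeta(s_\lambda)|^2\,,
\]
with $c,C$ independent of $K_0$ and $\sigma_0$. If $\sigma_0$ is small, then
$\D\pi=\eta^{-1}\phi((\Om-\lambda)/\eta)S\dd s$ is a probability measure, which by
\eqref{geom} is supported in $|s-s_\lambda|\lesssim\sigma_0$. Therefore
\[
  |\zeta(s_\lambda)|^2\,\lesssim\,\int\gamma|\zeta|^2\dd\pi+\sigma_0\|\zeta'\|_2^2\,.
\]
The left-hand side of \eqref{coer} equals $Q(\zeta)+K_0\int\gamma|\zeta|^2\dd\pi$.
We conclude by taking $\sigma_0$ small and $K_0$ large.
\end{proof}

The function $m_0$ is fixed from now on. We set
$\xi=\eta\min\bigl(1,(k\eta/S_\lambda)^{1/2}\bigr)$, with $\xi=\eta$ if
$S_\lambda=0$. The map $\eta\mapsto\xi$ is an increasing bijection of
$(0,\infty)$.

\begin{lem}\label{lem:m}
For all $k\ge1$ and $U,\zeta\in H^1(\R)$,
\[
  [m\zeta]_k\,\lesssim\,\xi^{-1}[\zeta]_k\,,\qquad
  \Bigl|\int\vartheta SU\zeta\Bigr|\,\lesssim\,\xi k^{-1}[U]_k[\zeta]_k\,.
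\]
\end{lem}

\begin{proof}
We have $|m|\lesssim\eta^{-1}$ and $|m'|\lesssim S(\eta+|\Om-\lambda|)^{-2}$. By
\eqref{m0}, the function $1-zm_0(z)$ has a primitive supported in $[-2,2]$. An
integration by parts thus gives
\[
  \Bigl|\int\vartheta SU\zeta\Bigr|\,\lesssim\,\eta\int_{|\Om-\lambda|\le2\eta}|(U\zeta)'|\,.
\]
Let $c$ be a small constant. If $k\eta\ge cS_\lambda$, then $\xi\approx\eta$, and
$|m'|\lesssim k/\eta$ by \eqref{geom}. Both bounds follow, since
$\|(U\zeta)'\|_1\lesssim k^{-1}[U]_k[\zeta]_k$. If $k\eta<cS_\lambda$, the last
integral is over an interval of length $O(\eta/S_\lambda)$, and we use
$\|(U\zeta)'\|_2\lesssim k^{-1/2}[U]_k[\zeta]_k$. Taking $\Om$ as integration
variable and using \eqref{geom}, we also find
$\|m'\|_2^2\lesssim S_\lambda\eta^{-3}$. Hence
$\|m'\zeta\|_2\le\|m'\|_2\|\zeta\|_\infty\lesssim\xi^{-1}[\zeta]_k$.
\end{proof}

\subsection{Estimate of the stream function}\label{ssec22}

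\begin{proof}[Proof of Theorem~\ref{thm:Ray}]
Let $A=\|w\|_Z$ and $B=\|f\|_{Z'}$. Let $\chi_R$ be a cutoff equal to $0$ for
$r\le R$ and to $1$ for $r\ge R+1$. We first find functions $U,\tilde\Gamma$,
independent of $\eta$, such that
\begin{equation}\label{red}
  [\psi]_k\,\lesssim\,\sup_{[\zeta]_k=1}\Bigl(\Bigl|\int\vartheta SU\zeta\Bigr|
  +\Bigl|\int m\tilde\Gamma\zeta\Bigr|\Bigr)\,,
\end{equation}
and
\begin{equation}\label{UG}
  [U]_k\lesssim A\,,\quad[\tilde\Gamma]_k^*\lesssim B\,,\quad
  [\chi_RU]_k\lesssim R^Ce^{-R^2/8}A\,,\quad
  [\chi_R\tilde\Gamma]_k^*\lesssim R^Ce^{-R^2/8}B\,.
\end{equation}

If $k\ge2$, we take $U=W/S$ and $\tilde\Gamma=\Gamma$. The bounds \eqref{UG} are
due to the Gaussian weight, because $r^2/S\approx\jp{r}^4$ and
$2\pi\int\Gamma\bar\zeta=\jp{f,\rho^{-1}\zeta e^{ik\theta}}$. They remain true if
$U$ and $\tilde\Gamma$ are multiplied by $\jp{r}^2$, and they also hold for
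$k=1$. Multiplying \eqref{Rays} by $m\bar\psi$, we get
\[
  [\psi]_k^2-\int gm|\psi|^2\,=\,-\int\vartheta W\bar\psi-\int m\Gamma\bar\psi\,,
\]
so that \eqref{red} follows from Lemma~\ref{lem:coer}.

If $k=1$, let $\cI\zeta(s)=\int_{-\infty}^se^{\sigma-s}\zeta(\sigma)\dd\sigma$,
and let $T=1-\gamma\cI$ be the wave operator of \cite{LWZ}. The function
$j=\cI W=\psi'-\psi$ satisfies $\|j\|_2=[\psi]_1$. Applying $\partial_s+1$ to both
sides, one checks that $\cI\Gamma=(\Om-\lambda)j+S\psi$. Consequently
\[
  (\Om-\lambda)\,TW\,=\,T\Gamma\,,\qquad TW\,=\,Se^s\Bigl(\frac{j}{Se^s}\Bigr)'\,,
\]
where the second identity uses $\gamma=2+S'/S$. We take $U=\jp{r}^2TW/S$ and
$\tilde\Gamma=\jp{r}^2T\Gamma$, so that $SU=\vartheta SU+m\tilde\Gamma$. The
bounds \eqref{UG} hold because $\cI$ is bounded in $H^{-1}$, because
$r^{-2}\cI W$ is the convolution of $w$ with $e^{-3s}\mathbf 1_{s>0}$, and because
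$\gamma$ has Gaussian decay. By the moment condition, $j$ also has Gaussian decay
as $r\to\infty$. For any compactly supported $\phi\in L^2$, we can thus write
\[
  \int j\phi\,=\,-\int SU\zeta\,,\qquad
  \zeta(s)\,=\,\frac{1}{\jp{r}^2S(s)e^s}\int_{-\infty}^sS(\sigma)e^\sigma\phi(\sigma)\dd\sigma\,.
\]
The kernel in this formula is $O(e^{\sigma-s})$, and
$|\zeta'|\lesssim|\zeta|+|\phi|$. So $[\zeta]_1\lesssim\|\phi\|_2$, which proves
\eqref{red}.

Lemma~\ref{lem:m} now gives $[\psi]_k\lesssim\xi A/k+B/\xi$ for all $\xi>0$. The
choice $\xi=\xi_*:=(kB/A)^{1/2}$ proves \eqref{Ray1}. (If $AB=0$, the same bound
shows that $\psi=0$.) Under the assumptions of \eqref{Ray2}, we have
$\Om-\lambda>2\eta_R$ for $r\le R+1$, where $\eta_R\approx R^{-3}$. If
$\eta\le\eta_R$, then $\vartheta=\vartheta\chi_R$ and
$[(1-\chi_R)m\zeta]_k\lesssim R^C[\zeta]_k$. Hence
\[
  [\psi]_k\,\lesssim\,R^Ce^{-R^2/8}\bigl(\xi A/k+B/\xi\bigr)+R^CB\,.
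\]
We take $\xi=\xi_*$ if the corresponding $\eta$ does not exceed $\eta_R$.
Otherwise we take $\eta=\eta_R$, in which case
$\eta_R^{3/2}\lesssim\xi\le\xi_*$. In both cases we obtain \eqref{Ray2}.
\end{proof}

\subsection{Estimate of the vorticity}\label{ssec23}

For $0<\delta\le1/4$ we denote $\varpi_\delta=\min(\jp{x}^2,\delta^{-2})$.

\begin{prop}\label{prop:vort}
If $f=f_0+\div(F_1+F_2)$ in \eqref{Ray}, then
\[
  \|w\|\,\lesssim\,\delta\|w\|_Z+\delta^{-1}\|\nabla\psi\|_2+\delta^{-4}\|f_0\|
  +\delta^{-5}\|F_1\|+\delta^{-3}\|\varpi_\delta F_2\|\,.
\]
\end{prop}

\begin{proof}
We may assume that $\delta\|w\|_Z\le\|w\|$. Let $r_\lambda=e^{s_\lambda}$. Choose
a radial cutoff $\chi$, with $0\le\chi\le1$ and $|\nabla\chi|\lesssim1/\delta$,
which vanishes if $r\le\delta$, $|r-r_\lambda|\le\delta$ or $r\ge2/\delta$, and
which equals $1$ outside the set where $r\le2\delta$, $|r-r_\lambda|\le2\delta$ or
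$r\ge1/\delta$. Since $\sup_rr\rho|w|^2\lesssim\|w\|\|w\|_Z$, we have
\[
  \jp{w,(1-\chi)w}\,\lesssim\,\delta\|w\|\|w\|_Z+\delta^2\|w\|_Z^2
  \,\lesssim\,\delta\|w\|\|w\|_Z\,.
\]
On the support of $\chi$, \eqref{geom} gives $|\Om-\lambda|\gtrsim\delta S/r$. The
function $n=\chi/(\Om-\lambda)$ therefore satisfies
\[
  |n|+\delta|\nabla n|\,\lesssim\,\frac{\jp{r}^4}{\delta r}\,\mathbf 1_{\delta\le r\le2/\delta}
  \,\lesssim\,\delta^{-2}\varpi_\delta\,\le\,\delta^{-4}\,.
\]
We take the scalar product of \eqref{Ray} with $nw$. The first term on the right
gives $\jp{w,\chi w}$. The second is bounded by
$C\delta^{-1}\|\psi/r\|_2\|w\|\le C\delta^{-1}\|\nabla\psi\|_2\|w\|$. Finally
$|\jp{f_0,nw}|\lesssim\delta^{-4}\|f_0\|\|w\|$, and an integration by parts yields
\[
  |\jp{\div F_i,nw}|\,\lesssim\,\delta^{-3}\|\varpi_\delta F_i\|\bigl(\delta\|w\|_Z+\|w\|\bigr)\,.
\]
As $\varpi_\delta\le\delta^{-2}$, the result follows.
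\end{proof}

\section{Stability of viscous vortices}\label{sec3}

\begin{thm}\label{thm:main}
There exist positive constants $c_0$, $C_0$, $\mu$ with the following property.
If $\alpha\in\R$ and $w_0\in X_1$ satisfies $\|w_0\|\le c_0(1+|\alpha|)^{1/2}$,
the solution of \eqref{weq} with initial data $w_0$ satisfies, for all $t\ge0$,
\begin{align}
  \|w(t)\|\,&\le\,C_0\,e^{-t}\,\|w_0\|\,,\label{main1}\\
  \|w^\perp(t)\|\,&\le\,C_0\exp\bigl(-\mu(1+|\alpha|)^{1/3}t\bigr)\,\|w_0\|\,.\label{main2}
\end{align}
\end{thm}

For bounded $\alpha$ this is contained in \eqref{Gallay}, and a reflection changes
the sign of $\alpha$. So we assume that $\alpha$ is large and positive, and we set
\[
  a\,=\,\alpha^{-1/6}\,,\qquad y\,=\,w^\perp\,.
\]
The length scale of the problem is $a$, the time scale is $a^2$, and the
threshold is $a^{-3}$. From now on $\psi$ denotes the stream function of $y$.

\subsection{Space-time estimates}\label{ssec31}

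Given $I=[0,T]$ and $d>0$, let
$\vf_d(t)=\min\bigl(1,\mathrm{dist}(t,\R\setminus I)/d\bigr)$. Let $I_d$ be the
subset of $I$ where $\vf_d<1$, whose measure is at most $2d$. Norms such as
$L^2X$ refer to the time interval $I$, or to $\R$ for functions multiplied by
$\vf_d$.

\begin{prop}\label{prop:st}
Let $w$ be a solution of \eqref{weq} in $X_1$ with $\sup_I\|w\|\le\ve a^{-3}$,
where $\ve$ is smaller than an absolute constant. If
$\|y\|_{L^\infty X}+\|y\|_{L^2Z}\le M$, then
\begin{equation}\label{st}
  \bigl\||\pt|^{1/8}y\bigr\|_{L^2X}\,\lesssim\,aM\,,\qquad
  \|\nabla\pt\psi\|_{L^2L^2}\,\lesssim\,a^2M\,.
\end{equation}
Moreover $\tilde y=\vf_{a^4}\,y$ satisfies, on the whole time axis,
\begin{equation}\label{ytilde}
  \partial_t\tilde y+\alpha\Lambda\tilde y\,=\,\tilde f\,,\qquad
  \|\tilde f\|_{L^2Z'}\,\lesssim\,a^{-2}M\,.
\end{equation}
The constants do not depend on $T$.
\end{prop}

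\begin{proof}
Let $v^\circ$ and $v^\perp$ be the velocity fields of $Pw$ and $y$. Then
\[
  \partial_ty+\alpha\Lambda y\,=\,\bigl(\div(F_1+F_2)\bigr)^\perp\,,\qquad
  F_1\,=\,\nabla y+\tfrac12\,xy\,,\quad F_2\,=\,-v^\circ y-v^\perp w\,.
\]
Set $V=\|\nabla\pt\psi\|_{L^2L^2}$ and $Y=\|y\|_{L^2X}+a^{-1}V+aM$. We have
$\|F_1\|_{L^2X}\lesssim M$, and Lemma~\ref{lem:vel} gives
\begin{equation}\label{F2}
  \|\varpi_aF_2\|_{L^2X}\,\lesssim\,\ve a^{-3}Y\,.
\end{equation}
The function $\vf_dy$ solves the same equation on $\R$, with the right-hand side
multiplied by $\vf_d$ and the additional source $\vf_d'y$. We take Fourier
transforms in $t$ and $\theta$, with dual variables $\tau$ and $k\ne0$. The
operator $\partial_t+\alpha\Lambda$ becomes $i\alpha k$ times the right-hand side
of \eqref{Ray}, with
\begin{equation}\label{lambda}
  \lambda\,=\,-\tau/(\alpha k)\,.
\end{equation}

We first take $d=a^4$. Then
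$\|\tilde f\|_{L^2Z'}\lesssim a^{-2}M+\ve a^{-3}Y$. We apply \eqref{Ray1},
Plancherel's theorem and the Cauchy-Schwarz inequality. On $I_d$ we simply use
$\|\nabla\pt\psi\|_2\lesssim\|y\|$, see Lemma~\ref{lem:trace}. This gives
\begin{equation}\label{Vbd}
  V^2\,\lesssim\,a^4M^2+\alpha^{-1}M\|\tilde f\|_{L^2Z'}\,\lesssim\,a^4M^2+\ve a^3MY\,.
\end{equation}

Next, let $y_k$ be the $k$-th angular mode of $y$, and let $F_{2,k}$ be the part
of $F_2$ whose polar components are proportional to $e^{ik\theta}$. We apply
Proposition~\ref{prop:vort} with $\delta=\delta_k=a|k|^{-1/6}$, and we take
$d=d_k=\delta_k^2$. Since $\alpha|k|=\delta_k^{-6}$ and
$\delta_k^2\varpi_{\delta_k}\le a^2\varpi_a$, we obtain
\[
  \|y_k\|_{L^2X}\,\lesssim\,\delta_k\Bigl(\|y_k\|_{L^2Z}
  +a^{-2}\|\nabla\pt\psi_k\|_{L^2L^2}+a^2\|\varpi_aF_{2,k}\|_{L^2X}\Bigr)
  +\|y_k\|_{L^2(I_{d_k},X)}\,.
\]
If $t\in I_{d_k}$ is at distance $t'$ from $\partial I$, then $t'\le a^2$ and
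$|k|\le(a^2/t')^3$. Therefore
\[
  \sum_k|k|^{1/4}\|y_k\|^2_{L^2(I_{d_k},X)}\,\le\,2M^2\int_0^{a^2}(a^2/t')^{3/4}\dd t'
  \,\lesssim\,a^2M^2\,.
\]
Summing over $k$ and using \eqref{F2}, we arrive at
\begin{equation}\label{Ybd}
  \bigl\||\pt|^{1/8}y\bigr\|_{L^2X}\,\lesssim\,aM+a^{-1}V+\ve Y\,.
\end{equation}
By \eqref{Vbd} and \eqref{Ybd} we have $Y\lesssim aM+(\ve aMY)^{1/2}+\ve Y$. Hence
$Y\lesssim aM$ if $\ve$ is small, and all assertions follow.
\end{proof}

This is already enough to enlarge the basin of attraction in \cite{GS}.

\begin{cor}\label{cor:A}
Let $\|\cdot\|_\cA$ be the norm of $L^2(\R^2,\cA\dd x)$. There exist
$c,C,\mu>0$ such that, for all $\alpha\in\R$, any solution of \eqref{weq} with
vanishing mass and first moments and with
$\|w_0\|_\cA\le c(1+|\alpha|)^{1/2}$ satisfies
$\|w(t)\|_\cA\le Ce^{-\mu t}\|w_0\|_\cA$ for all $t\ge0$.
\end{cor}

\begin{proof}
Bounded values of $\alpha$ are covered by \cite[Theorem~4.5]{GS}. In this proof
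all norms are taken with the weight $\cA$. It is shown in \cite[Section~4.1]{GS}
that Arnold's quadratic form $J$ satisfies $J(w)\approx\|w\|^2$ and
\[
  \frac{\D}{\D t}J(w)+c\bigl(\|w\|^2+\|\nabla w\|^2\bigr)\,\le\,
  \frac12\Bigl|\int\frac{\partial_r\cA}{r}\,(\pt\psi)\,w^2\dd x\Bigr|\,.
\]
The dissipation controls $\|w\|_Z^2$, because $x\cdot\nabla\cA\ge r^2\cA/4$. In
the integral we may replace $w^2$ by $w^2-(Pw)^2=y(w+Pw)$. Let
$M=\|w\|_{L^\infty X}+\|w\|_{L^2Z}$ on an interval $[t_0,t_1]$ where
$\|w\|\le\ve a^{-3}$. By \eqref{tri} and \eqref{st},
\[
  M^2\,\lesssim\,\|w(t_0)\|^2+a^2M\cdot aM\cdot\ve a^{-3}\,,
\]
so that $M\lesssim\|w(t_0)\|$ if $\ve$ is small. By continuity this holds for all
$0\le t_0<t_1$, provided $c$ is small. Thus
$\sup_{t\ge t_0}\|w\|^2+\int_{t_0}^\infty\|w\|^2\dd t\lesssim\|w(t_0)\|^2$, which
implies exponential decay.
\end{proof}

\subsection{An Arnold functional for a time-dependent vortex}\label{ssec32}

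We return to the weight $G^{-1}$. Proposition~\ref{prop:st} does not yield
\eqref{main2} directly, because the radial part of $w$ decays slowly and can feed
energy into $y$. We therefore include the smooth portion of the radial part in
the reference flow. Given a radial function $h_0\in X_1$, we write
\[
  h(t)\,=\,e^{(t+a^2)\cL}h_0\,,\qquad b\,=\,\alpha G+h\,,\qquad \om\,=\,b+z\,.
\]
Then $b$ is a solution of \eqref{NS}, $w=h+z$, and $z^\perp=y$.

\begin{prop}\label{prop:step}
There is an absolute constant $C_*\ge1$ with the following property. For any
$K\ge1$ there is $\ve>0$ such that, if $\alpha$ is large, $N=\ve a^{-3}$,
$\|h_0\|\le N$, $z(0)\in X_1$ and $\|z(0)\|\le N/(2C_*)$, then on the interval
$[0,Ka^2]$
\begin{equation}\label{step}
  \|z\|_{L^\infty X}+\|z\|_{L^2Z}+a^{-1}\|y\|_{L^2X}\,\le\,C_*\|z(0)\|\,.
\end{equation}
\end{prop}

The proof occupies this section and the next one. We work on an interval
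$I=[0,T]\subset[0,Ka^2]$ on which $\|z\|\le N$, and we set
$M=\|z\|_{L^\infty X}+\|z\|_{L^2Z}$. Proposition~\ref{prop:st} applies on $I$. No
implicit constant below depends on $K$ or $\ve$. We define two radii
$R_2<R_1$, both of order $(\log\alpha)^{1/2}$, by
\[
  e^{-R_1^2/8}\,=\,a^{7/5}\,,\qquad e^{-R_2^2/8}\,=\,a^{6/5}\,.
\]
For large $\alpha$ we have $R_1\ge R_2+4$, and $G^{1/2}\ge a^{3/2}$ when
$r\le R_1+3$.

Write $\partial_rb=-\frac\alpha2\,rG(1+q)$, where $q=-2\partial_rh/(\alpha rG)$.
Lemma~\ref{lem:heat} gives
\begin{equation}\label{qbd}
  |\partial_r^j\partial_t^nq|\,\lesssim\,\ve a^{-j-2n}\qquad\hbox{for }
  r\le R_1+3\,,\quad j\le2\,,\quad n\le1\,.
\end{equation}
In particular $b$ is strictly decreasing on $[0,R_1+3]$. It need not be monotone
further out. Let $\chi$ be a radial cutoff equal to $1$ for $r\le R_1$ and to $0$
for $r\ge R_1+1$, and let $p=-\chi q/(1+q)$. Since $\partial_rq$ vanishes at the
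origin, we have
\[
  |p|\,\lesssim\,\ve\,,\qquad|\partial_rp|\,\lesssim\,\frac{\ve r}{a(r+a)}\,,\qquad
  |\partial_tp|\,\lesssim\,\ve a^{-2}\,.
\]
We express $p$ as a function of the vorticity. Define $\Theta(\sigma,t)$ by
$\Theta(b(r,t),t)=p(r,t)$ for $r\le R_1+1$, and extend it to all $\sigma\in\R$ by
a constant on each side. Thus $|\Theta|\lesssim\ve$, and $\Theta=0$ for
$\sigma\le b(R_1+1,t)$. Finally, let $D(r)=\alpha a(r+a)G(r)$ for $r\le R_1+2$,
and $D(r)=D(R_1+2)$ for larger $r$.

\begin{lem}\label{lem:Theta}
For all $r\ge0$ and $\sigma\in\R$, we have $\Theta(b)=p$ and
\[
  a|\partial_rb|+a^2|\partial_tb|\,\lesssim\,D\,,\qquad
  |\Theta(b+\sigma)-\Theta(b)|\,\lesssim\,\ve|\sigma|/D\,,\qquad
  |\partial_t\Theta|\,\lesssim\,\ve a^{-2}\,.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:heat}, $|\partial_tb|\lesssim\alpha$ for $r\le1$, whereas for
$r\ge1$
\[
  |h|+a|\partial_rh|+a^2|\partial_th|\,\lesssim\,\ve\alpha a^{5/2}G^{1/2}\,.
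\]
With \eqref{qbd}, this gives the first bound for $r\le R_1+2$. It extends to
larger $r$ because $rG$ and $G^{1/2}$ are decreasing there.

For the second bound we may assume that $|\sigma|\le cD(r)$, with $c$ small. If
$r\ge R_1+2$, then $b+|\sigma|\le3\alpha G(R_1+2)<b(R_1+1)$, and both values of
$\Theta$ vanish. This also shows that $\Theta(b)=p$ everywhere. If $r\le R_1+2$,
then $b(r)-b(r+a)\gtrsim D(r)$, and $b(r-a)-b(r)\gtrsim D(r)$ when $r\ge a$. So
each value between $b(r)$ and $b(r)+\sigma$ either exceeds $b(0)$, or equals
$b(r')$ with $|r'-r|\le a$. In the first case $\partial_\sigma\Theta=0$. In the
second case
\[
  |\partial_\sigma\Theta|\,=\,\frac{|\partial_rp(r')|}{|\partial_rb(r')|}
  \,\lesssim\,\frac{\ve}{D(r')}\,\approx\,\frac{\ve}{D(r)}\,.
\]
The last bound follows from
$\partial_t\Theta=\partial_tp-\partial_\sigma\Theta\,\partial_tb$, and from
$\partial_t\Theta=\partial_tp(0,t)$ when $\sigma>b(0)$.
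\end{proof}

Our functional is
\[
  \cE\,=\,\int_{\R^2}\frac{\cB}{G}\dd x\,,\qquad
  \cB(z,b,t)\,=\,\int_0^z(z-\sigma)\bigl(1+\Theta(b+\sigma,t)\bigr)\dd\sigma\,.
\]
Clearly $\cE\approx\|z\|^2$. The density $\cB$ is a Casimir density minus its
tangent at $b$. For this reason the rapid variations of $p$ produce no cubic term
in the following estimate.

\begin{lem}\label{lem:energy}
Let $\nu=(1-\chi)\,\partial_rh/r$. If $\ve$ is small, then
\begin{equation}\label{energy}
  \cE'+c\|z\|_Z^2\,\le\,C\ve a^{-2}\|z\|^2
  +C\|\nabla\pt\psi\|_2\bigl\||\pt|^{1/8}y\bigr\|\,\|z\|+\jp{y,\nu\,\pt\psi}\,.
\end{equation}
\end{lem}

\begin{proof}
The partial derivatives of $\cB$ are
\[
  \cB_z\,=\,z+\int_0^z\Theta(b+\sigma)\dd\sigma\,,\qquad \cB_b\,=\,\cB_z-(1+p)z\,.
\]
Let $D_t=\partial_t+u\cdot\nabla$, where $u$ is the full velocity field. We have
$x\cdot u=-\pt\psi$, hence $u\cdot\nabla b=\frac\alpha2G(1+q)\pt\psi$. Since
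$D_tz=\cL z-u\cdot\nabla b$ and $D_tb=\partial_tb+u\cdot\nabla b$, we find
\[
  \cE'\,=\,\jp{\cL z,\cB_z}+\int\frac{\cB_b\,\partial_tb+\cB_t}{G}\dd x
  -\frac12\int\frac{\cB\,\pt\psi}{G}\dd x-\frac\alpha2\int(1+p)(1+q)\,z\,\pt\psi\dd x\,.
\]
We treat the four terms in order. As
$\nabla(\cB_z-z)=\Theta(\om)\nabla z+(\Theta(\om)-\Theta(b))\nabla b$,
Lemma~\ref{lem:Theta} gives $\|\cB_z-z\|_Z\lesssim\ve\|z\|_Z+\ve a^{-1}\|z\|$. So
the first term is at most $-c\|z\|_Z^2+C\ve a^{-2}\|z\|^2$. By the same lemma,
$|\cB_b\,\partial_tb|+|\cB_t|\lesssim\ve a^{-2}z^2$. In the third term we may
subtract the radial function $\cB(Pz,b,t)$ from $\cB$. The difference is
$O(|y|(|z|+|Pz|))$, and we apply \eqref{tri}. Finally
$(1+p)(1+q)=1+(1-\chi)q$ and $\int z\,\pt\psi\dd x=0$, so that the last term
equals $\jp{y,\nu\,\pt\psi}$.
\end{proof}

\subsection{The contribution of the tail}\label{ssec33}

The last term in \eqref{energy} comes from the region where $b$ may fail to be
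monotone. A direct use of \eqref{st} would lose a factor $1/a$. To recover it, we
observe that the stream function is smaller at the frequencies that resonate with
the tail.

\begin{lem}\label{lem:tail}
If $\alpha$ is large, then
$\bigl|\int_I\jp{y,\nu\,\pt\psi}\dd t\bigr|\lesssim\ve M^2$.
\end{lem}

\begin{proof}
We denote by $L$ any fixed power of $\log\alpha$. The function $\nu$ is supported
in $r\ge R_1$, and by Lemma~\ref{lem:heat}
\begin{equation}\label{nubd}
  \|\nu\|\lesssim\ve a^{-4}\,,\qquad\|\nu\|_Z+\|G^{-1/2}\nu\|_\infty\lesssim\ve a^{-5}\,,
  \qquad\|\partial_t\nu\|\lesssim\ve a^{-6}\,.
\end{equation}
We repeatedly use \eqref{mult} and \eqref{st}. The set $I_{a^4}$ contributes at
most $Ca^2M\cdot\ve a^{-4}\cdot a^2M=C\ve M^2$. So we may replace $y$ by the
function $\tilde y$ in \eqref{ytilde}, and $\psi$ by the corresponding stream
function $\tilde\psi$. In the Fourier variables \eqref{lambda}, we decompose
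$\tilde\psi=\psi^{\rm lo}+\psi^{\rm hi}$ according as $\lambda\le\lambda_2$ or
$\lambda>\lambda_2$, where $\lambda_2=\Om|_{r=R_2+2}$.

\smallskip\noindent{\bf Low frequencies.} By \eqref{Ray2} with $R=R_2$, and by
\eqref{ytilde},
\[
  \|\nabla\pt\psi^{\rm lo}\|_{L^2L^2}\,\lesssim\,L\bigl(a^4+a^{6/5}a^2\bigr)M\,.
\]
The contribution of $\psi^{\rm lo}$ is thus at most
$CaM\cdot\ve a^{-4}\cdot La^{16/5}M=C\ve La^{1/5}M^2$.

\smallskip\noindent{\bf High frequencies.} Let $\chi_1$ be a cutoff equal to $0$
for $r\le R_1-1$ and to $1$ for $r\ge R_1$. On its support
$\lambda_2-\Om\ge1/L$. We define $\Xi$ by
\[
  \widehat\Xi\,=\,\frac{\chi_1\,\widehat{\psi^{\rm hi}}}{\alpha(\Om-\lambda)}\,,
  \qquad\hbox{so that}\qquad
  \|\nabla\Xi\|_{L^2L^2}\,\lesssim\,\frac L\alpha\,\|\nabla\tilde\psi\|_{L^2L^2}\,\lesssim\,La^8M\,.
\]
On the support of $\nu$ we have
$(\partial_t+\alpha\Om\pt)\Xi=\pt\psi^{\rm hi}$. Integrating by parts and using
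\eqref{ytilde}, we obtain
\[
  \int\jp{\tilde y,\nu\,\pt\psi^{\rm hi}}\dd t\,=\,-\int\Bigl(\jp{\tilde y,\Xi\,\partial_t\nu}
  +\jp{\tilde f,\nu\,\Xi}-\frac\alpha2\jp{G\,\pt\tilde\psi,\nu\,\Xi}\Bigr)\dd t\,.
\]
By \eqref{nubd} and \eqref{mult},
$\|\nu\,\Xi\|_Z\lesssim\ve a^{-5}\|\nabla\Xi\|_2$. Moreover
$\|G\mathbf 1_{r\ge R_1}\|=a^{7/5}$. Up to a factor $CM^2$, the three terms are
therefore bounded by
\[
  a\cdot\ve a^{-6}\cdot La^8\,,\qquad a^{-2}\cdot\ve a^{-5}\cdot La^8\,,\qquad
  a^{-6}\cdot a^{7/5}a^2\cdot\ve a^{-4}\cdot La^8\,.
\]
Each of them is at most $\ve La$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We integrate \eqref{energy} from $0$ to any time in $I$. By \eqref{st}, the cubic
term contributes at most $Ca^2M\cdot aM\cdot N=C\ve M^2$. Together with
Lemma~\ref{lem:tail}, this gives
\[
  M^2\,\le\,C\|z(0)\|^2+C\ve(K+1)M^2\,.
\]
If $\ve K$ is small, then $M\lesssim\|z(0)\|$. In view of \eqref{st}, inequality
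\eqref{step} holds on $I$ with an absolute constant $C_*$. In particular
$\|z\|\le N/2$ on $I$, and by continuity we can take $T=Ka^2$.
\end{proof}

\subsection{Iteration}\label{ssec34}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be a large constant to be fixed below, and let $N=\ve\alpha^{1/2}$ be as
in Proposition~\ref{prop:step}. Assume that $\|w_0\|\le N/(2C_*)$. We construct
times $t_j$ and decompositions $w(t_j)=e^{a^2\cL}h_j+z_j$, with $h_j\in X_1$
radial, such that
\begin{equation}\label{ind}
  \|z_j\|\,\le\,2^{-j}\|w_0\|\,,\qquad\|h_j\|\,\le\,2C_*(1-2^{-j})\|w_0\|\,.
\end{equation}
We start from $t_0=0$, $h_0=0$ and $z_0=w_0$. Given $t_j$, we apply
Proposition~\ref{prop:step} with initial time $t_j$. By \eqref{step}, there is a
time $t_{j+1}\in[t_j+Ka^2/2,\,t_j+Ka^2]$ at which
\[
  a\|z\|_Z+\|y\|\,\lesssim\,K^{-1/2}\|z_j\|\,.
\]
At that time the radial part of $z$ is smooth enough to be moved into the
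reference flow. We set
\[
  h_{j+1}\,=\,e^{(t_{j+1}-t_j)\cL}h_j+Pz(t_{j+1})\,,\qquad
  z_{j+1}\,=\,y(t_{j+1})+\bigl(1-e^{a^2\cL}\bigr)Pz(t_{j+1})\,.
\]
The spectral theorem gives $\|(1-e^{a^2\cL})Pz\|\lesssim a\|z\|_Z$. Hence
$\|z_{j+1}\|\le CK^{-1/2}\|z_j\|$, and we fix $K$ so that $CK^{-1/2}\le1/2$. We
also have
\begin{equation}\label{hrec}
  \|h_{j+1}\|\,\le\,e^{-(t_{j+1}-t_j)}\|h_j\|+C_*\|z_j\|\,,
\end{equation}
which completes the induction.

For $t\in[t_j,t_{j+1}]$ we have $t\le(j+1)Ka^2$ and
$\|y(t)\|\le\|z(t)\|\le C_*2^{-j}\|w_0\|$. Since $a^{-2}=\alpha^{1/3}$, this
proves \eqref{main2}. If $\alpha$ is so large that $e^{Ka^2}\le3/2$, then
\eqref{ind} and \eqref{hrec} give $e^{t_j}\|h_j\|\le6C_*\|w_0\|$ and
$e^t\|z(t)\|\le2C_*\|w_0\|$. This proves \eqref{main1}.
\end{proof}

\section{Optimality of the exponent}\label{sec4}

We now make the argument of Section~\ref{ssec12} rigorous.

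\begin{thm}\label{thm:opt}
If $\alpha$ is large and $\alpha^{-1/4}\le\delta\le\alpha^{-1/12}$, there exists
$w_0\in X_1$ such that the solution of \eqref{weq} satisfies
\[
  \|w_0\|\,\lesssim\,\alpha\delta^3\,,\qquad\|w^\perp(T)\|\,\ge\,\alpha^{-21}\,,
  \qquad\hbox{where}\quad T\,=\,\frac{\delta^2}{200\log\alpha}\,.
\]
Consequently, for any $C_0,\mu>0$ and all large $\alpha$, estimate \eqref{main2}
fails for some $w_0\in X_1$ with $\|w_0\|\le C_\mu\alpha^{1/2}(\log\alpha)^3$.
The second estimate in \eqref{Gallay} fails for some $w_0\in X_1$ with
$\|w_0\|\le C_\mu\alpha^{1/2}(\log\alpha)^{9/2}$.
\end{thm}

\begin{proof}
The last two assertions follow from the first, by taking
$\delta^2=5000\mu^{-1}\alpha^{-1/3}(\log\alpha)^n$ with $n=2$ and $n=3$. Let
$\phi$ be a smooth nonincreasing cutoff, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$.

\smallskip\noindent{\bf Step 1:} {\em A vortex with a flat core.} Set
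\[
  \beta_0\,=\,\bigl(1-(1-\alpha^{-4})\,\phi(r/\delta)\bigr)G\,,\qquad
  b_0(r)\,=\,\frac{\alpha'}{2}\int_r^\infty\beta_0(\sigma)\,\sigma\dd\sigma\,,
\]
where $\alpha'$ is chosen so that $b_0$ has mass $\alpha$. The function
$b_0-\alpha'G$ is $O(\alpha'\delta^2)$ and is supported in $r\le2\delta$. Thus
$\alpha'=\alpha(1+O(\delta^4))$ and $\|b_0-\alpha G\|\lesssim\alpha\delta^3$.

The function $b=e^{t\cL}b_0$ is a radial solution of \eqref{NS}. Writing
$\partial_rb=-\alpha'r\beta/2$, we find $\partial_t\beta=\cL_4\beta$, where
\[
  \cL_4\,=\,\partial_r^2+\frac3r\,\partial_r+\frac r2\,\partial_r+2
\]
is the radial part of the Fokker-Planck operator in $\R^4$. By Mehler's formula,
the value of $\beta/G$ at $\xi\in\R^4$ is the expectation of $\beta_0/G$ at
$e^{-t/2}\xi+(2-2e^{-t})^{1/2}\mathcal N$, where $\mathcal N$ is a standard normal
vector. The random displacement exceeds $\delta/2$ with probability
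$O(e^{-\delta^2/(32t)})$. For $0\le t\le T$ we deduce that
\begin{equation}\label{beta}
  \alpha^{-4}G\,\le\,\beta\,\le\,G\quad\hbox{everywhere}\,,\qquad
  \beta\,\le\,2\alpha^{-4}G\quad\hbox{for }r\le\delta/2\,.
\end{equation}

\smallskip\noindent{\bf Step 2:} {\em Stability of that vortex.} Let
$\varsigma=\alpha^{-20}$, and let $z_0$ be a multiple of
$\phi(4r/\delta)\,r^2\cos2\theta$ with $\|z_0\|_2=\varsigma$. We take
$w_0=b_0-\alpha G+z_0$. Then $z=\om-b$ satisfies
\[
  \partial_tz+\Om_b\,\pt z+\tfrac12\,\alpha'\beta\,\pt\psi+v\cdot\nabla z\,=\,\cL z\,,
\]
where $\Om_b$ is the angular velocity of $b$, and $v$ is the velocity field of
$z$. As before $y=z^\perp=w^\perp$. Consider $\cE=\int y^2\beta^{-1}\dd x$. The two
linear advection terms do not contribute to $\cE'$. If $y_k=r\zeta(r)e^{ik\theta}$,
then $\cL y_k=r\bigl(\cL_4-\frac12-(k^2-1)r^{-2}\bigr)\zeta\,e^{ik\theta}$, and
\[
  \int_0^\infty\Bigl(2\,\mathrm{Re}\,\frac{\bar\zeta\,\cL_4\zeta}{\beta}
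  -\frac{|\zeta|^2\cL_4\beta}{\beta^2}\Bigr)r^3\dd r
  \,=\,-2\int_0^\infty\beta\,\Bigl|\partial_r\frac\zeta\beta\Bigr|^2r^3\dd r\,.
\]
So the diffusion and the time dependence of $\beta$ together give a nonpositive
contribution. Using \eqref{beta}, the bound $\|v\|_\infty\lesssim\|z\|_Z$ and
Lemma~\ref{lem:trace}, we obtain
\[
  \cE'\,\lesssim\,\alpha^4\|z\|\|z\|_Z^2\,,\qquad
  \frac{\D}{\D t}\|z\|^2+c\|z\|_Z^2\,\lesssim\,\alpha\cE+\|z\|\|z\|_Z^2\,.
\]
Let $M=\|z\|_{L^\infty X}+\|z\|_{L^2Z}$ on $[0,t]$, with $t\le T$. Then
$\cE\lesssim\alpha^4(\varsigma^2+M^3)$ and $M^2\lesssim\alpha^5(\varsigma^2+M^3)$.
By continuity, $M^2\lesssim\alpha^5\varsigma^2$ and
$\cE\lesssim\alpha^4\varsigma^2$ up to time $T$. In view of \eqref{beta}, this
implies
\begin{equation}\label{ycore}
  \|y\|\,\lesssim\,\alpha^2\varsigma\,,\qquad\|y\|_{L^2(r\le\delta/2)}\,\lesssim\,\varsigma\,.
\end{equation}

\smallskip\noindent{\bf Step 3:} {\em Persistence of the perturbation.} Let
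$\zeta(t)$ be the function $z_0$ rotated by the angle $\int_0^t\Om_b(0,t')\dd t'$.
It is supported in $r\le\delta/2$, where $|\Om_b-\Om_b(0,t)|\lesssim\alpha^{-3}$ by
\eqref{beta}. We have
\begin{align*}
  \frac{\D}{\D t}\int y\zeta\dd x\,=\,&\int y\Bigl(\Delta\zeta-\tfrac12\,x\cdot\nabla\zeta
  +\bigl(\Om_b-\Om_b(0,t)\bigr)\pt\zeta\Bigr)\dd x\\
  &-\frac{\alpha'}2\int\beta\zeta\,\pt\psi\dd x+\int z\,v\cdot\nabla\zeta\dd x\,.
\end{align*}
By \eqref{beta} and \eqref{ycore}, the first term is $O(\delta^{-2}\varsigma^2)$
and the second is $O(\alpha^{-1}\varsigma^2)$. The third is bounded by
$\|z\|_2\|v\|_4\|\nabla\zeta\|_4\lesssim M^2\delta^{-3/2}\varsigma\lesssim\varsigma^2$.
Since $T\delta^{-2}\to0$ as $\alpha\to\infty$, we have
$\int y\zeta\dd x\ge\varsigma^2/2$ at time $T$. Hence
$\|y(T)\|\ge\|y(T)\|_2\ge\varsigma/2$.
\end{proof}

\section{Global maximization of the free energy}\label{sec5}

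As in \cite[Section~3]{GS}, let $X_M$ be the set of nonnegative functions of mass
$M>0$ for which $\om\log(1+|x|)$ and $\om\log(1+\om)$ are integrable. For such
functions $E(\om)$ is finite and $\om\log\om$ is integrable, see
\cite[Propositions~2.2 and 3.1]{GS}.

\begin{thm}\label{thm:max}
Let $\Phi\in C^0([0,\infty))\cap C^2((0,\infty))$, with $\Phi(0)=0$. Assume that
$-\sigma\Phi''(\sigma)$ is a positive and nondecreasing function of $\sigma>0$.
Let $\bar\om\in X_M$ be a positive, radially decreasing $C^1$ function such that
$\bar\psi-\Phi'(\bar\om)$ is constant. Then the free energy \eqref{Fdef} satisfies
\[
  F(\om)\,\le\,F(\bar\om)\qquad\hbox{for all }\om\in X_M\,.
\]
If $-\sigma\Phi''(\sigma)$ is strictly increasing, equality holds only for the
translates of $\bar\om$.
\end{thm}

\begin{proof}
Define $H(u)=e^u\Phi(e^{-u})$ and
\[
  \Pi(\sigma)\,=\,\Phi(\sigma)-\sigma\Phi'(\sigma)\,=\,-\int_0^\sigma\tau\Phi''(\tau)\dd\tau\,.
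\]
If $\sigma=e^{-u}$, then $H'(u)=\Pi(\sigma)/\sigma$ is the mean of a
nondecreasing function over $(0,\sigma)$. So $H$ is concave, and it is strictly
concave under the last assumption.

Symmetric decreasing rearrangement preserves $X_M$ and $\int\Phi(\om)\dd x$. It
increases $E$, strictly unless $\om$ is a translate of its rearrangement
\cite[Lemma~2]{CL}. We may thus assume that $\om$ is radial and nonincreasing.
For $0<m<M$, let $s(m)$ be the area of the centered disk that carries the mass
$m$, and let $e^{-u(m)}$ be the value of $\om$ on its boundary. Then
$u\in L^1(0,M)$ and $s(m)=\int_0^me^u$. By Newton's theorem,
\[
  F(\om)\,=\,\int_0^M\Bigl(H(u)-\frac m{4\pi}\log\frac{s}{\pi}\Bigr)\dd m\,.
\]
Let $\bar s,\bar u$ correspond to $\bar\om$. We have
$\D\Pi(\bar\om)=-\bar\om\dd\bar\psi=-m\dd m/(4\pi\bar s)$. Integrating from $m$ to
$M$ gives
\[
  H'(\bar u(m))\,=\,\frac{e^{\bar u(m)}}{4\pi}\int_m^M\frac{m'}{\bar s(m')}\dd m'\,.
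\]
This function is bounded, because $\bar\om$ is. Jensen's inequality, for the
probability measure $e^{\bar u}\dd m'/\bar s(m)$ on $(0,m)$, shows that
\[
  \log\frac{s(m)}{\bar s(m)}\,\ge\,\frac1{\bar s(m)}\int_0^m(u-\bar u)\,e^{\bar u}\dd m'\,.
\]
We multiply by $m/(4\pi)$, integrate, and apply Fubini's theorem. The result is
\[
  F(\bar\om)-F(\om)\,\ge\,\int_0^M\Bigl(H(\bar u)+H'(\bar u)(u-\bar u)-H(u)\Bigr)\dd m\,\ge\,0\,.
\]
If $H$ is strictly concave, equality forces $u=\bar u$, hence $\om=\bar\om$.
\end{proof}

In the following examples the relation $\Phi'(\bar\om)=\bar\psi$ determines $\Phi$
on the range of $\bar\om$. As in \cite[Examples~3.6 and 3.7]{GS}, we use the same
formula for all $\sigma>0$.

\begin{ex}\rm
For the Gaussian vortex $\bar\om=e^{-r^2/4}$ we have
\[
  -\sigma\Phi''(\sigma)\,=\,\frac{\sigma-1}{\log\sigma}\,=\,\int_0^1\sigma^\tau\dd\tau\,,
\]
which is strictly increasing. So $\bar\om$ is the unique global maximizer in
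$X_{4\pi}$, up to translations.
\end{ex}

\begin{ex}\rm
For $\bar\om=(1+r^2)^{-\kappa}$ we set $\xi=\sigma^{-1/\kappa}$ and find
\[
  -4\kappa(\kappa-1)\,\sigma\Phi''(\sigma)\,=\,\frac{\xi-\xi^{2-\kappa}}{\xi-1}
  \,=\,1+(\kappa-2)\int_0^1(1-\tau+\tau\xi)^{1-\kappa}\dd\tau\,.
\]
Thus $\bar\om$ is a global maximizer if $\kappa\ge2$, and it is unique up to
translations if $\kappa>2$. For $1<\kappa<2$ the second variation of $F$ at fixed
mass takes positive values \cite[Section~2.2]{GS}, so the range $\kappa\ge2$ is
the largest possible.
\end{ex}

\appendix
\section{Appendix}

\subsection{Bounds on the stream function and the velocity}\label{ssecA1}

\begin{lem}\label{lem:trace}
Assume that $P\phi=0$ and $Py=0$, and that $\nu$ is radial. Then
\begin{align}
  \|\nu\phi\|\,&\lesssim\,\|\nu\|\,\|\nabla\phi\|_2\,,\label{mult}\\
  \int|\phi\,y\,z|\,\rho\dd x\,&\lesssim\,\|\nabla\phi\|_2\,\bigl\||\pt|^{1/8}y\bigr\|\,\|z\|\,.\label{tri}
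\end{align}
Moreover the stream function of $y$ satisfies $\|\nabla\pt\psi\|_2\lesssim\|y\|$.
\end{lem}

\begin{proof}
Since $|k||\phi_k(r)|^2\le[\phi_k]_k^2$, the norm of $\phi(r,\cdot)$ in
$H^{1/2}(S^1)$ is bounded by $C\|\nabla\phi\|_2$ for every $r$. This gives
\eqref{mult}. For \eqref{tri} we use H\"older's inequality on each circle, with
$H^{1/2}\subset L^8$ and $H^{1/8}\subset L^{8/3}$. Finally, the second equation in
\eqref{Rays} implies that
$|k|[\psi_k]_k\le\|r^2y_k\|_{L^2(\D s)}\lesssim\|y_k\|$.
\end{proof}

\begin{lem}\label{lem:vel}
Let $w\in Z$ have zero mean, and let $y=w^\perp$ have stream function $\psi$. The
velocity fields $v^\circ$ of $Pw$ and $v^\perp$ of $y$ satisfy
\[
  \|\varpi_av^\circ\|_\infty\,\lesssim\,\|w\|\,,\qquad
  \|\varpi_av^\perp\|_\infty\,\lesssim\,a^{-1}\|\nabla\psi\|_2+a\|y\|_Z\,.
\]
\end{lem}

\begin{proof}
The quantity $2\pi r|v^\circ|$ is the modulus of the integral of $w$ over the disk
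of radius $r$, or equivalently over its complement. The first bound follows from
the Cauchy-Schwarz inequality. Next, $\Delta v^\perp=\nabla^\perp y$. Interior
$H^2$ regularity and scaling give
\[
  |v^\perp(x)|\,\lesssim\,\delta^{-1}\|v^\perp\|_{L^2(B(x,\delta))}+\delta\|\nabla y\|_{L^2(B(x,\delta))}\,.
\]
We take $\delta=a\varpi_a(x)/2\le\jp{x}/2$, and we observe that
$\jp{x}^4\|\nabla y\|_{L^2(B(x,\delta))}\lesssim\|y\|_Z$.
\end{proof}

\subsection{Smoothing of radial functions}\label{ssecA2}

\begin{lem}\label{lem:heat}
Let $h=e^{(t+a^2)\cL}h_0$, where $h_0$ is radial and $\|h_0\|\le N$. For $t\ge0$
and any fixed integers $i,j,n\ge0$, we have
$\|\jp{x}^i\nabla^j\partial_t^nh\|\lesssim Na^{-i-j-2n}$. Moreover
\begin{align*}
  |\partial_t^nh|\lesssim Na^{-1-2n}\,,\quad
  \bigl|\partial_r^j\partial_t^n(r^{-1}\partial_rh)\bigr|\,&\lesssim\,Na^{-3-j-2n}&&\hbox{for }r\le1\,,\\
  |\partial_r^j\partial_t^nh|\,&\lesssim\,Na^{-1/2-j-2n}\,G^{1/2}&&\hbox{for }r\ge1\,.
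\end{align*}
\end{lem}

\begin{proof}
As $\cL$ is conjugate to the harmonic oscillator, we have
$\|\jp{x}^i\nabla^jf\|\lesssim\|(1-\cL)^{(i+j)/2}f\|$, and the first bound follows
from the spectral theorem. For $r\le1$ we use the inequality
$\|f\|_\infty^2\lesssim\|f\|_2\|\nabla^2f\|_2$ and the formula
$r^{-1}\partial_rh=\int_0^1(\partial_1^2h)(\sigma r,0)\dd\sigma$. For $r\ge1$ we
apply $r|f(r)|^2\le2\int_r^\infty|f\,\partial_rf|\,r'\dd r'$ to
$f=G^{-1/2}\partial_r^j\partial_t^nh$.
\end{proof}

\end{document}
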